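\documentclass[12pt,fleqn]{article}
\usepackage{amsfonts,amsmath,amsthm,enumerate}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}

\begin{document}
\title{Localization for the Random Phase Kicked Rotor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the quantum kicked rotor with independent random phases, a
unitary Anderson model whose free operator has infinite range. We prove
exponential dynamical localization for every kick strength $K$. For
uniformly distributed phases and $K\ge5$ the localization length is at most
$300K^2$, which is the order predicted by Chirikov, Izrailev and
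Shepelyansky. A bound quadratic in the bandwidth holds for every symmetric
unitary band matrix with such phases. We also prove localization for phases
with arbitrary bounded densities. This includes arbitrarily weak random
perturbations of the deterministic rotor.
\end{abstract}

\section{Introduction}

The kicked rotor is the basic example of a periodically driven system whose
classical and quantum dynamics differ at large times. For strong kicks the
classical momentum is observed to diffuse. The quantum momentum follows this
diffusion for a while and then stops spreading. This was discovered
numerically in~\cite{ccif} and later seen in experiments with cold
atoms~\cite{moore}. In the momentum representation the evolution over one
period is the operator
\begin{equation}\label{main}
U=DS
\end{equation}
on $\ell^2(\Z)$, where $S$ is the matrix of multiplication by
$e^{-iK\cos\varphi}$ in the Fourier basis and
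$D=\mathrm{diag}\{e^{-i\theta_n}\}$ with $\theta_n=Tn^2/2$. Fishman, Grempel
and Prange~\cite{fgp} explained the suppression of diffusion as Anderson
localization, treating the $\theta_n$ as if they were independent and
uniformly distributed. The model in which they are is known as the random
phase kicked rotor. It is expected to be localized for every $K$, with a
localization length proportional to the classical diffusion constant, i.e.\
of order $K^2$~\cite{cis,shep}. See~\cite{izr} for a review.

Rigorous results on operators of the form (\ref{main}) have required weak
kicks or short range. Bourgain~\cite{bour} proved localization for the
deterministic rotor with small $K$ and most values of the other parameters.
For random phases, the fractional moment method applies to band matrices $S$
close to the identity~\cite{joye,hjs2}. At arbitrary disorder, a
five-diagonal $S$ was treated in~\cite{bhj,hjs1,hs,hjs2} by means of
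$2\times2$ transfer matrices. The rotor has no finite transfer matrices, as
its $S$ has infinite range. There are localization results for self-adjoint
long range operators on $\Z$, e.g.~\cite{jm,lsz}, and the transformation
of~\cite{fgp} turns the rotor into such an operator. However, the resulting
hopping has the symbol $\tan(\frac K2\cos\varphi)$, which is singular for
$K\ge\pi$. To our knowledge, localization for the random phase rotor has
remained open for large $K$, even without a bound on the localization length.

Our purpose is to prove localization for all $K$, together with the
predicted upper bound on the localization length. For uniformly distributed
phases and $K\ge5$ we show that
\begin{equation}\label{intro}
\E\Big(\sup_{t\in\Z}|\langle e_x,U^te_y\rangle|\Big)
\le 3\exp\Big(-\frac{|x-y|}{300K^2}\Big),
\end{equation}
see Corollary~\ref{rotor}. All we use about $S$ is that it is equal to its
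transpose and that its entries are small outside a band of width $W$. The
localization length is then at most $16W^2$ (Theorem~\ref{uniform}). In
Theorem~\ref{density} we prove exponential dynamical localization, with a
non-explicit rate, for independent phases with bounded densities. These need
not be identically distributed, so they may be concentrated arbitrarily
close to the values $Tn^2/2$.

The law $W^2$ is also the one which governs self-adjoint random band
matrices. There the first polynomial bound is due to Schenker~\cite{sch},
the bound $W^2$ to Drogin~\cite{dro}, and delocalization on shorter scales to
Yau and Yin~\cite{yy}; see also~\cite{yin}. These models have a number of
random entries per site which grows with $W$. The rotor has one random
variable per site and a deterministic $S$. In this respect it is closer to
the Anderson model on a strip, for which the bounds of~\cite{bstrip,bgv} are
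at least exponential in the width. Pure point spectrum for the
nearest neighbor Anderson model on $\Z^2$ with uniformly distributed
potential was recently announced in~\cite{oai}.

Our argument resembles the way in which Hamza and Stolz~\cite{hs} verify the
hypotheses of Furstenberg's theorem for the five-diagonal model. They change
one phase at a time. The effect of such a change is a M\"obius map which does
not depend on the spectral parameter, and an adjoint relation between
products of these maps forces hyperbolic behavior. We apply single phase
variations to a different object, the amplitude $f$ with which a wave
returns to its source when all sites outside a finite set absorb it. A single
phase again acts on $f$ by a M\"obius map. The symmetry of $S$ takes the
place of the adjoint relation: it makes the derivative of this map the
\emph{square} of the amplitude with which the wave arrives at the site. As
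long as flux escapes, $f$ therefore performs a non-degenerate random walk in
the hyperbolic disc and is driven to the boundary. The escaping flux is
shared among $O(W)$ sites, and this produces the rate $W^{-2}$.

Several further ingredients are classical. That an average over a phase
amounts to absorption is the unitary form of Lloyd's observation~\cite{lloyd}.
Following a scattering matrix while the sample grows is the approach
of~\cite{dor,mpk} to disordered wires. Section~\ref{sec:density} uses
Furstenberg's martingale~\cite{fur} and a finite volume criterion of the type
introduced in~\cite{asfh}. The passage from fractional moments~\cite{am} to
dynamics in Section~\ref{sec:dyn} follows~\cite{sw,aiz,hjs2}. We include
proofs of the versions that we need.

We do not prove a lower bound on the localization length. The deterministic
rotor and singular distributions of the phases are not covered by our
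results.

\section{The Model}\label{sec:model}

Let $e_n$, $n\in\Z$, be the standard basis of $\ell^2(\Z)$ and write
$A(x,y)=\langle e_x,Ae_y\rangle$. By $\D$ we denote the open unit disc and by
$\T$ the unit circle. Integrals and densities on $\T$ refer to normalized
Lebesgue measure.

Throughout, $S$ is a unitary operator on $\ell^2(\Z)$ with the following two
properties.
\begin{enumerate}[(S1)]
\item $S(x,y)=S(y,x)$ for all $x,y\in\Z$.
\item There are $\alpha\in(0,1]$ and $W\in\N$ with
$512\,W\le\alpha e^{\alpha W/2}$ such that
\[ |S(x,y)|\le e^{-\alpha|x-y|}\quad\text{whenever }|x-y|>W. \]
\end{enumerate}
Property (S1) expresses time reversal invariance. The numerical condition in
(S2) can always be arranged by increasing $W$, and for $\alpha=1$ it holds
for all $W\ge20$. Thus (S2) holds for every $S$ with exponentially decaying
entries, and for band matrices $W$ can be taken to be the larger of $20$ and
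the bandwidth.

For the rotor with $K>0$ we have $S(x,y)=(-i)^{x-y}J_{x-y}(K)$, where $J_k$
is the Bessel function. Property (S1) holds because the cosine is even. For
$k\ge4K$,
\[ |J_{\pm k}(K)|\le\frac{(K/2)^k}{k!}\le\Big(\frac{eK}{2k}\Big)^k\le e^{-k}, \]
so that (S2) holds with
\begin{equation}\label{Wrotor}
\alpha=1,\qquad W=\lceil 4\max(K,5)\rceil .
\end{equation}
If the cosine is replaced by any even real analytic periodic function, then
a shift of the contour in the Fourier integral gives (S2) with a fixed
$\alpha$ and $W=O(K)$ as $K\to\infty$.

Let $\zeta_n=e^{-i\theta_n}$, $n\in\Z$, be independent $\T$-valued random
variables with densities bounded by a constant $M\ge1$. The case $M=1$ is
that of uniformly distributed phases. We set
\[ U_\omega=D_\omega S,\qquad D_\omega=\mathrm{diag}\{\zeta_n\}, \]
and measure localization by
\[ Q(x,y)=\sup\{|F(U_\omega)(x,y)|:\ F:\T\to\overline{\D}\text{ Borel}\}. \]
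In particular, $|U_\omega^t(x,y)|\le Q(x,y)$ for all $t\in\Z$. Our hypotheses
are invariant under translations of $\Z$ and under multiplication of all
$\zeta_n$ by a fixed $\lambda\in\T$. The latter allows us to absorb the
spectral parameter into the phases.

We now introduce the objects which replace transfer matrices. A \emph{weight}
is a sequence $\xi=(\xi_n)_{n\in\Z}$ with $|\xi_n|\le1$, and
$\Xi=\mathrm{diag}\{\xi_n\}$. A site $n$ with $\xi_n=0$ is called
\emph{absorbing}. The weight is \emph{admissible} if $1-\Xi S$ has a bounded
inverse, which is the case if $\sup|\xi_n|<1$. For admissible $\xi$ let
\[ R_\xi=S(1-\Xi S)^{-1}=(S^{-1}-\Xi)^{-1}. \]
By (S1) we have $R_\xi(x,y)=R_\xi(y,x)$. Also $R_0=S$, and for two admissible
weights
\begin{equation}\label{resolvent}
R_{\xi'}-R_\xi=R_\xi(\Xi'-\Xi)R_{\xi'}=R_{\xi'}(\Xi'-\Xi)R_\xi .
\end{equation}

Choose an absorbing site $x$, the \emph{source}, and define
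\[ \psi=(1-\Xi S)^{-1}e_x,\qquad \tau=S\psi=R_\xi e_x,\qquad
f=\tau_x,\qquad L=1-|f|^2 . \]
Thus $\tau_n$ is the amplitude arriving at $n$ and $f$ is the return
amplitude. From $\psi=e_x+\Xi\tau$ we see that $\psi_x=1$ and
$\psi_n=\xi_n\tau_n$ for $n\ne x$. Since $\|\psi\|=\|\tau\|$, this gives the
conservation law
\begin{equation}\label{flux}
L=\sum_{n\ne x}(1-|\xi_n|^2)\,|\tau_n|^2 .
\end{equation}
Hence $|f|\le1$, and $|\tau_n|^2\le L$ at every absorbing site $n\neq x$. In
particular, $|R_\xi(x,y)|\le1$ whenever $x$ and $y$ are absorbing. Unless
stated otherwise, the source is $x=0$.

For a finite set $\Lambda\subset\Z$, we write $R_\Lambda$, $\psi^\Lambda$,
$\tau^\Lambda$, $L_\Lambda$ for the quantities belonging to the random weight
which is $\zeta_n$ on $\Lambda$ and zero elsewhere. The last three are used
only if $\Lambda$ does not contain the source.

\section{The Main Results}\label{sec:results}

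For uniformly distributed phases the localization length is at most
quadratic in $W$, whatever the entries of $S$ inside the band.

\begin{Theorem}\label{uniform}
Assume {\upshape(S1)} and {\upshape(S2)}, and let the phases be uniformly
distributed. Then $U_\omega$ almost surely has pure point spectrum, and for
all $x,y\in\Z$
\[ \E\,Q(x,y)\le3\exp\Big(-\frac{|x-y|}{16W^2}\Big). \]
\end{Theorem}

For the rotor this takes the following form.

\begin{Corollary}\label{rotor}
Let $U_\omega$ be the random phase kicked rotor with $K>0$, and let
$\ell=300\max(K,5)^2$.
\begin{enumerate}[\upshape(i)]
\item $\E\,Q(x,y)\le3e^{-|x-y|/\ell}$ for all $x,y\in\Z$.
\item Almost surely, $U_\omega$ has an orthonormal basis of eigenvectors
$\phi$, each satisfying
$\limsup_{|n|\to\infty}|n|^{-1}\ln|\phi_n|\le-1/\ell$.
\item The kinetic energy is bounded: with an absolute constant $C$,
\[ \E\Big(\sup_{t\in\Z}\sum_n n^2\,|U_\omega^t(n,0)|^2\Big)
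\le C\,(\ell\ln\ell)^2 . \]
\end{enumerate}
\end{Corollary}

Localization itself does not depend on the phases being uniform.

\begin{Theorem}\label{density}
Assume {\upshape(S1)} and {\upshape(S2)}, and let the phases have densities
bounded by $M$. Then $U_\omega$ almost surely has pure point spectrum, with a
basis of exponentially decaying eigenvectors. There are $C<\infty$ and$\gamma>0$, depending only on $\alpha$, $W$ and $M$, such that for all
$x,y\in\Z$
\[ \E\,Q(x,y)\le Ce^{-\gamma|x-y|}. \]
\end{Theorem}

For example, Theorem~\ref{density} applies to the rotor with
$\theta_n=Tn^2/2+\varepsilon\omega_n$, where the $\omega_n$ are independent
and uniform on $[-1,1]$, for all $K$, $T$ and $\varepsilon>0$. Assumption
(S1) cannot be omitted from either theorem: if $S$ is the shift, then
transport is ballistic for every choice of phases.

Section~\ref{sec:single} describes the effect of changing one phase. The
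fractional moment bounds behind Theorems~\ref{uniform} and~\ref{density} are
derived in Sections~\ref{sec:uniform} and~\ref{sec:density}, and the proofs
are completed in Section~\ref{sec:dyn}.

\section{Variation of a Single Phase}\label{sec:single}

Let $\xi$ be admissible, let $m$ be an absorbing site, and put
$\rho=R_\xi(m,m)$, so that $|\rho|\le1$. For $|w|\le1$ let $\xi^w$ be the
weight obtained by replacing $\xi_m$ with $w$. This is a rank one
perturbation of $S^{-1}-\Xi$. Therefore $\xi^w$ is admissible whenever
$w\rho\ne1$, and
\begin{equation}\label{rankone}
R_{\xi^w}(x,y)=R_\xi(x,y)+\frac{w\,R_\xi(x,m)R_\xi(m,y)}{1-w\rho}.
\end{equation}
Two special cases will be used repeatedly. Taking $x=m$ gives
\begin{equation}\label{row}
R_{\xi^w}(m,y)=\frac{R_\xi(m,y)}{1-w\rho}.
\end{equation}
If $0$ is absorbing and $m\ne0$, then the symmetry of $R_\xi$ shows that the
return amplitude for $\xi^w$ is
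\begin{equation}\label{moebius}
f(w)=f+\frac{w\,\tau_m^2}{1-w\rho}.
\end{equation}
This is the M\"obius map described in the introduction.

Call a random weight \emph{regular} if its entries are independent, all but
finitely many are zero, and each is either a constant of modulus at most
$1/2$ or has a density on $\T$ bounded by $M$. The condition $w\rho\neq1$
excludes at most one point, which lies on $\T$. Filling in the entries one at
a time, we see that regular weights are almost surely admissible. Below, $C$
denotes constants which depend only on $\alpha$, $W$ and $M$.

\begin{Lemma}\label{apriori}
Let $\xi$ be a regular random weight.
\begin{enumerate}[\upshape(i)]
\item $\E|1-\xi_n\rho|^{-1/2}\le2M$ for every $n$ and every constant
$\rho\in\overline\D$.
\item $\E\big(|R_\xi(x,y)|^{1/2}\,\big|\,\xi_n,\ n\ne x,y\big)\le4M^2$ for all
$x,y\in\Z$.
\item If $\xi_0=0$ and $\xi$ vanishes outside $[-N,N]$, then
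$\E|\tau_n|^{1/2}\le Ce^{-\alpha(|n|-N)/2}$ for $|n|>N$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) For a constant entry the bound is clear. Otherwise we use that
$\int_\T|1-w\rho|^{-1/2}dw$ is non-decreasing in $|\rho|$, by subharmonicity,
and at most $\frac1\pi\int_0^\pi(2\theta/\pi)^{-1/2}d\theta=\sqrt2$.

(ii) Begin with the weight in which $x$ and $y$ are absorbing, for which the
matrix element has modulus at most one. If $x\ne y$, restore $\xi_x$ and then
$\xi_y$. By (\ref{row}) and symmetry,
\[ |R_\xi(x,y)|\le|1-\xi_x\rho|^{-1}\,|1-\xi_y\rho'|^{-1}, \]
where $\rho'\in\overline\D$ does not depend on $\xi_y$, and
$\rho\in\overline\D$ depends on neither $\xi_x$ nor $\xi_y$. Apply (i) first
to $\xi_y$ and then to $\xi_x$. For $x=y$ there is only one factor.

(iii) We have $\tau_n=\sum_{|y|\le N}S(n,y)\psi_y$, with
$|S(n,y)|\le e^{\alpha W}e^{-\alpha|n-y|}$. Moreover,
$\E|\psi_y|^{1/2}\le4M^2$ by (ii). The claim follows from the subadditivity
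of the square root.
\end{proof}

For an absorbing site $n\ne0$ we define
\[ h_n=|\tau_n|^4\,L^{-7/4}, \]
with $h_n=0$ if $L=0$. By (\ref{flux}), $0\le h_n\le L^{1/4}$. The next lemma
is the central step. Its first part says that giving the site $m$ a uniform
phase lowers $L^{1/4}$ on average by a multiple of $h_m$. Its second part
says that this does not reduce, on average, the gain available at the
other sites.

\begin{Lemma}\label{drift}
Let $\xi$ be admissible, and let $0$ and $m\neq0$ be absorbing. Denote by
$L(w)$ and $h_n(w)$ the quantities belonging to $\xi^w$. Then
\begin{enumerate}[\upshape(i)]
\item $\displaystyle\int_\T L(w)^{1/4}\,dw\le L^{1/4}-\frac3{16}\,h_m$,
\item $\displaystyle\int_\T h_n(w)\,dw\ge h_n$ for every absorbing site
$n\notin\{0,m\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $\tau_m=0$, then by (\ref{rankone}) the vector $\tau$ does not depend on
$w$, and both claims are trivial. Let $\tau_m\ne0$. Then $L>0$, and
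(\ref{flux}) with source $m$ gives $|\rho|^2\le1-|\tau_m|^2<1$. Hence $f(w)$
and $\tau_n(w)$ are holomorphic near $\overline\D$. As $|f(w)|\le1$ on
$\overline\D$ and $|f(0)|<1$, the maximum principle shows that $L(w)>0$ in
$\D$. The function
\[ -\ln L(w)=\sum_{k\ge1}\frac{|f(w)|^{2k}}{k} \]
is subharmonic there. Consequently $|g(w)|^2L(w)^{-7/4}$ is subharmonic in
$\D$ for every holomorphic $g$, being the exponential of a subharmonic
function (or zero).

With $g=\tau_n^2$ we find that $h_n(w)$ is subharmonic. It is continuous on
$\overline\D$, also at zeros of $L(w)$, because $h_n(w)\le L(w)^{1/4}$. This
proves (ii).

For (i) let $u(w)=L(w)^{1/4}$ and $v(w)=|f'(w)|^2L(w)^{-7/4}$.
Differentiation gives
\[ \Delta u=-\Big(1-\frac14|f(w)|^2\Big)\,v\le-\frac34\,v . \]
The function $v$ is subharmonic, and $v(0)=h_m$ since $f'(0)=\tau_m^2$ by
(\ref{moebius}). Thus the mean $\bar u(r)$ of $u$ over $|w|=r$ satisfies
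\[ \frac1r\big(r\,\bar u'(r)\big)'\le-\frac34\,h_m,\qquad 0<r<1. \]
Integrating twice we get $\bar u(r)\le u(0)-\frac3{16}h_mr^2$. Now let
$r\to1$.
\end{proof}

\section{Uniformly Distributed Phases}\label{sec:uniform}

In this section $M=1$. We let the sample grow in layers of thickness $W$, and
set
\[ \Lambda_k=\{n:0<|n|\le kW\},\qquad B_0=\{0\},\qquad
B_j=\Lambda_j\setminus\Lambda_{j-1}\quad(j\ge1). \]

\begin{Proposition}\label{fmuniform}
For all $k\ge0$ and $y\in\Z$,
\[ \E|\psi_y^{\Lambda_k}|^{1/2}\le3\exp\Big(-\frac{|y|}{16W^2}\Big). \]
\end{Proposition}

For finite $\Lambda\subset\Z\setminus\{0\}$ put
$a(\Lambda)=\E L_\Lambda^{1/4}$. We first record what Lemma~\ref{drift} gives
when several sites are added.

\begin{Lemma}\label{layer}
Let $\Lambda$ and $B\neq\emptyset$ be disjoint finite subsets of
$\Z\setminus\{0\}$. Then $a(\Lambda\cup B)\le a(\Lambda)$ and
\begin{equation}\label{layerineq}
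a(\Lambda\cup B)\le a(\Lambda)-\frac3{16|B|}
\Big(a(\Lambda)-2\sum_{n\notin\Lambda\cup B\cup\{0\}}
\E|\tau_n^\Lambda|^{1/2}\Big).
\end{equation}
Moreover, for $y\in\Lambda$,
\begin{equation}\label{inside}
\E|\psi_y^\Lambda|^{1/2}\le2\,a(\Lambda\setminus\{y\}).
\end{equation}
\end{Lemma}

\begin{proof}
Write $B=\{m_1,\dots,m_p\}$ and
$\Lambda^i=\Lambda\cup\{m_1,\dots,m_i\}$. Integrating over $\zeta_{m_i}$ with
Lemma~\ref{drift}(i), we get
\[ a(\Lambda^i)\le a(\Lambda^{i-1})-\frac3{16}\,\E\,h_{m_i}^{\Lambda^{i-1}}. \]
Applying Lemma~\ref{drift}(ii) to $\zeta_{m_{i-1}},\dots,\zeta_{m_1}$ in turn
shows that $\E\,h_{m_i}^{\Lambda^{i-1}}\ge\E\,h_{m_i}^\Lambda$. Therefore
\[ a(\Lambda\cup B)\le a(\Lambda)-\frac3{16}\,\E\sum_{m\in B}h_m^\Lambda , \]
which contains the first claim. Let $L=L_\Lambda$, and let $F$ be the sum of
$|\tau_n^\Lambda|^2$ over $n\notin\Lambda\cup B\cup\{0\}$. By (\ref{flux}),
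$\sum_{m\in B}|\tau_m^\Lambda|^2=L-F$. If $L>0$, the Cauchy--Schwarz
inequality and $F\le L$ yield
\[ |B|\sum_{m\in B}h_m^\Lambda\ge(L-F)^2L^{-7/4}
\ge L^{1/4}-2FL^{-3/4}\ge L^{1/4}-2F^{1/4}. \]
The resulting inequality is trivial if $L=0$. Bounding $F^{1/4}$ by the sum
of the fourth roots of its terms, we obtain (\ref{layerineq}).

Finally, by (\ref{row}) and (\ref{flux}),
\[ |\psi_y^\Lambda|=\frac{|\tau_y^{\Lambda\setminus\{y\}}|}{|1-\zeta_y\rho|}
\le\frac{L_{\Lambda\setminus\{y\}}^{1/2}}{|1-\zeta_y\rho|}, \]
where $\rho$ and the numerator do not depend on $\zeta_y$. Thus
(\ref{inside}) follows from Lemma~\ref{apriori}(i).
\end{proof}

If $S$ is a band matrix of width $W$, then the sum in (\ref{layerineq})
vanishes for $\Lambda=\Lambda_k$ and $B=B_{k+1}$, and each layer reduces $a$
by a factor $1-3/(32W)$. It remains to check that the tails of $S$ do not
spoil this.

\begin{proof}[\textbf{Proof of Proposition~\ref{fmuniform}}]
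Let $a_k=a(\Lambda_k)$ for $k\ge0$, and $a_{-1}=1$. By (\ref{inside}), the
monotonicity of $a$, and $\psi_0=1$,
\begin{equation}\label{insidelayer}
\E|\psi_y^{\Lambda_k}|^{1/2}\le2a_{j-1}\qquad\text{for }y\in B_j,\ 0\le j\le k.
\end{equation}
If $y\in B_j$ and $|n|>(k+1)W$, then $|n-y|>(k+1-j)W\ge W$. Hence (S2) gives
\[ \sum_{|n|>(k+1)W}|S(n,y)|^{1/2}\le\frac4\alpha\,e^{-\alpha(k+1-j)W/2}. \]
Using $\tau=S\psi$, the bound $|B_j|\le2W$ and (\ref{insidelayer}), we find
\begin{align*}
\sum_{|n|>(k+1)W}\E|\tau_n^{\Lambda_k}|^{1/2}
&\le\frac{16W}{\alpha}\sum_{j=0}^ke^{-\alpha(k+1-j)W/2}\,a_{j-1}\\
&\le\frac1{32}\sum_{j=0}^k4^{j-k}a_{j-1}.
\end{align*}
The last step uses $512W\le\alpha e^{\alpha W/2}$, which also implies
$e^{\alpha W/2}\ge4$. Now (\ref{layerineq}) with $B=B_{k+1}$ becomes
\begin{equation}\label{recursion}
a_{k+1}\le\Big(1-\frac3{32W}\Big)a_k
+\frac3{32W}\cdot\frac1{16}\sum_{j=0}^k4^{j-k}a_{j-1}.
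\end{equation}

We claim that $a_j\le q^j$ for all $j\ge-1$, where $q=1-1/(16W)$. This is
clear for $j=-1$ and $j=0$. If it holds for $j\le k$, then the sum in
(\ref{recursion}) is at most $q^k/(q-\frac14)\le2q^k$, and so
\[ a_{k+1}\le q^k\Big(1-\frac3{32W}\cdot\frac78\Big)\le q^{k+1}. \]
This proves the claim. For $y\in B_j$ with $j\le k$ we have $j\ge|y|/W$, and
(\ref{insidelayer}) gives
\[ \E|\psi_y^{\Lambda_k}|^{1/2}\le2q^{j-1}\le3e^{-j/(16W)}
\le3e^{-|y|/(16W^2)}. \]
For $|y|>kW$ we have $\psi_y^{\Lambda_k}=0$.
\end{proof}

\section{Phases with Bounded Densities}\label{sec:density}

For $M>1$ an average over a phase is no longer equivalent to absorption. We
recover absorbing sites by analytic continuation in finitely many phases.
Together with (\ref{moebius}), this shows that the escaping amplitudes are
small on some bounded scale.

\begin{Lemma}\label{small}
For $p\in\N$ and $\eta>0$ there is $N_0=N_0(p,\eta,\alpha,W,M)$ with the
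following property. For every finite $\Lambda\subset\Z\setminus\{0\}$ there
is an integer $N\in[0,N_0]$ such that, with $I=\Lambda\cap[-N,N]$,
\[ \E|\tau_m^I|^2\le\eta\qquad\text{for all }m\in\Lambda\text{ with }
N<|m|\le N+p. \]
\end{Lemma}

\begin{proof}
Let $b>p$ and $k$ be positive integers, to be chosen at the end. Let
$f=R_\Lambda(0,0)$, and let $f_N$ be its conditional expectation given the
$\zeta_n$ with $|n|\le N$. The increments of this martingale are orthogonal
and $|f|\le1$. Hence there is $N\in\{0,b,\dots,(k-1)b\}$ with
\begin{equation}\label{increment}
\E|f_{N+b}-f_N|^2\le1/k .
\end{equation}
Divide $\Lambda$ into the parts $I$, $B$ and $O$ on which $|n|\le N$,
$N<|n|\le N+b$ and $|n|>N+b$, respectively. We may assume $B\neq\emptyset$.
Write $f(\xi_I,\xi_B,\xi_O)$ for the return amplitude of a weight supported
in $\Lambda$. For fixed $\zeta_I$ define
\[ \Phi(w)=\E_O\,f(\zeta_I,w,\zeta_O),\qquad w\in\D^B, \]
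where $\E_O$ is the average over $\zeta_O$. Almost surely the weight with
$w=0$ is admissible, and then so are those with $w\in\D^B$, by the
discussion preceding (\ref{rankone}). Thus, for almost every $\zeta_I$,
$\Phi$ is holomorphic and bounded by one. Almost all weights with $w\in\T^B$
are admissible as well. By dominated convergence, $\Phi$ has radial limits
almost everywhere on $\T^B$, and $\Phi(\zeta_B)=f_{N+b}$ almost surely.

Let $g=(\Phi-f_N)/2$, so that $\ln|g|\le0$, and let $\nu$ be the distribution
of $\zeta_B$. If all coordinates of $w$ have modulus at most $1/2$, then the
Poisson kernel of the polydisc at $w$ is at least $3^{-|B|}$. The density of
$\nu$ is at most $M^{|B|}$, and $|B|\le2b$. Since $\ln|g|$ is subharmonic in
each variable, we obtain, with $\beta=(3M)^{-2b}$,
\[ \ln|g(w)|\le3^{-|B|}\int_{\T^B}\ln|g|\le\beta\int\ln|g|\,d\nu
\le\frac\beta2\ln\int|g|^2\,d\nu . \]
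By (\ref{increment}) and Jensen's inequality, $\E|g(w)|\le k^{-\beta/2}$. Now
fix $m\in B$ with $|m|\le N+p$, and let $w^m\in\D^B$ have the entry $1/2$ at
$m$ and zeros elsewhere. We have shown that
\begin{equation}\label{continued}
\E|\Phi(w^m)-\Phi(0)|\le4k^{-\beta/2}.
\end{equation}

Next we remove the sites in $O$. Let $w\in\{0,w^m\}$, and consider the
regular weights $\xi=(\zeta_I,w,0)$ and $\xi'=(\zeta_I,w,\zeta_O)$. By
(\ref{resolvent}), their return amplitudes differ by
\[ \delta=\sum_{n\in O}R_\xi(0,n)\,\zeta_n\,R_{\xi'}(n,0). \]
As $\xi$ vanishes outside $[-N-p,N+p]$, the Cauchy--Schwarz inequality and
Lemma~\ref{apriori}(ii),(iii) give
$\E|\delta|^{1/4}\le Ce^{-\alpha(b-p)/4}$. Since $|\delta|\le2$, it follows
that
\begin{equation}\label{removed}
\E|\Phi(w)-f(\zeta_I,w,0)|\le\E|\delta|\le Ce^{-\alpha(b-p)/4}.
\end{equation}
On the other hand, (\ref{moebius}) shows that
\[ |f(\zeta_I,w^m,0)-f(\zeta_I,0,0)|=\frac{|\tau_m^I|^2}{|2-\rho|}
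\ge\frac13|\tau_m^I|^2 . \]
Combining this with (\ref{continued}) and (\ref{removed}), we arrive at
\[ \E|\tau_m^I|^2\le12k^{-\beta/2}+Ce^{-\alpha(b-p)/4}. \]
Choose first $b$ and then $k$ so that the right hand side is at most $\eta$,
and set $N_0=kb$.
\end{proof}

In one dimension, smallness on a single scale implies exponential decay.

\begin{Proposition}\label{fmdensity}
There are $C<\infty$ and $\gamma>0$, depending only on $\alpha$, $W$ and $M$,
such that for all finite $\Lambda\subset\Z$ and all $x,y\in\Z$
\[ \E|R_\Lambda(x,y)|^{1/4}\le Ce^{-\gamma|x-y|}. \]
\end{Proposition}

\begin{proof}
Let $p$, $\eta$ and $0<\gamma\le\alpha/8$ be parameters, on which the
constants $C$, $C_1$, $C_2$ below do not depend. For $\kappa\in\N$ consider
the metric $d(x,y)=\min(|x-y|,\kappa)$, and put
\[ \Gamma=\sup_{\Lambda,x,y}e^{\gamma d(x,y)}\,\E|R_\Lambda(x,y)|^{1/4}. \]
This is finite by Lemma~\ref{apriori}(ii). We will bound it independently of
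$\kappa$.

By (\ref{row}) and Lemma~\ref{apriori}(i), replacing $\Lambda$ by
$\Lambda\setminus\{x\}$ costs at most a factor $(2M)^{1/2}$. After a
translation we may therefore assume $x=0\notin\Lambda$. Choose $N\le N_0$ and
$I$ as in Lemma~\ref{small}. By (\ref{resolvent}),
\begin{equation}\label{expansion}
R_\Lambda(0,y)=\tau_y^I+\sum_{m\in\Lambda\setminus I}
\tau_m^I\,\zeta_m\,R_\Lambda(m,y).
\end{equation}
For the first term, Lemma~\ref{apriori}(ii),(iii) gives
$e^{\gamma|y|}\E|\tau_y^I|^{1/4}\le Ce^{\gamma N_0}$.

To estimate the term belonging to $m$, let $J=\{n\in\Lambda:|n|>|m|\}$. Two
more applications of (\ref{resolvent}) give
\begin{align}
|R_\Lambda(m,y)|&\le\sum_{|u|\le|m|}\big(1+|R_\Lambda(m,u)|\big)\,|R_J(u,y)|,
\label{second}\\
|R_J(u,y)|&\le|S(u,y)|+\sum_{v\in J}|S(u,v)|\,|R_J(v,y)|.\label{third}
\end{align}
Condition on $\zeta_J$. This fixes $R_J$, while $\tau_m^I$ is independent of
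$\zeta_J$ and the sites $m$, $u$ do not belong to $J$. Put
$\epsilon_m=(\E|\tau_m^I|^{1/2})^{1/2}$. From (\ref{second}), the conditional
Cauchy--Schwarz inequality and Lemma~\ref{apriori}(ii) we get
\[ \E|\tau_m^IR_\Lambda(m,y)|^{1/4}
\le C\epsilon_m\sum_{|u|\le|m|}\E|R_J(u,y)|^{1/4}. \]
The sums
\[ \sum_{u\in\Z}|S(u,y)|^{1/4}e^{\gamma|u-y|}\qquad\text{and}\qquad
\sum_{|u|\le|m|<|v|}|S(u,v)|^{1/4}e^{\gamma|u-v|} \]
are bounded uniformly in $y$ and $m$, the second one because an interval has
only two endpoints. Since $d(0,y)\le|m|+d(u,y)$ for $|u|\le|m|$, inequality
(\ref{third}) now yields
\[ e^{\gamma d(0,y)}\,\E|\tau_m^IR_\Lambda(m,y)|^{1/4}
\le C\epsilon_me^{\gamma|m|}(1+\Gamma). \]

For $m\in\Lambda\setminus I$ we have $\epsilon_m\le\eta^{1/8}$ if
$|m|\le N+p$, by Lemma~\ref{small}, and in any case
$\epsilon_m\le Ce^{-\alpha(|m|-N)/4}$, by Lemma~\ref{apriori}(iii). Summing
over $m$ in (\ref{expansion}) and taking the supremum, we obtain
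\[ \Gamma\le C_1e^{\gamma N_0}+C_2e^{\gamma N_0}
\big(p\,e^{\alpha p/8}\eta^{1/8}+e^{-\alpha p/8}\big)(1+\Gamma). \]
Choose $p$ and then $\eta$ so that
$C_2(p\,e^{\alpha p/8}\eta^{1/8}+e^{-\alpha p/8})\le1/4$. This determines
$N_0$. Then choose $\gamma$ with $e^{\gamma N_0}\le2$. We conclude that
$\Gamma\le4C_1+1$, and the proposition follows as $\kappa\to\infty$.
\end{proof}

\section{Dynamical Localization}\label{sec:dyn}

We finally pass from the finite volume bounds to the operator $U_\omega$.
There is no loss in the rate of decay.

\begin{Proposition}\label{dynamics}
Let $0<s<1$, $A<\infty$ and $\gamma>0$. Suppose that for all $x,y\in\Z$,
$k\in\N$ and $\lambda\in\T$, the vector $\psi$ belonging to the source $x$
and to the weight which is $\lambda\zeta_n$ for $0<|n-x|\le kW$, and zero
elsewhere, satisfies
\begin{equation}\label{hyp}
\E|\psi_y|^s\le Ae^{-\gamma|x-y|}.
\end{equation}
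Then $\E\,Q(x,y)\le MAe^{-\gamma|x-y|}$. Almost surely, $U_\omega$ has an
orthonormal basis of eigenvectors $\phi$, each satisfying
$\limsup_{|n|\to\infty}|n|^{-1}\ln|\phi_n|\le-\gamma$.
\end{Proposition}

\begin{proof}
Fix $x$. For $z\in\D$ let $\psi(z)$ and $f(z)$ belong to the source $x$ and
the weight $\xi_n=z\zeta_n$, $n\ne x$. They do not depend on $\zeta_x$.

\textbf{Step 1: Infinite volume.} If this weight is restricted to
$|n-x|\le kW$, then $\psi_y$ is a rational function of $z$ without poles in
$\D$. For such a function, $\ln|\psi_y|$ is bounded above by the Poisson
integral of its boundary values, and by Jensen's inequality so is
$|\psi_y|^s$. Thus (\ref{hyp}) extends from $\lambda\in\T$ to $z\in\D$. For
$z\in\D$ the Neumann series shows that the restricted $\psi_y$ converges to
$\psi_y(z)$ as $k\to\infty$. By Fatou's lemma,
\begin{equation}\label{infinite}
\E|\psi_y(z)|^s\le Ae^{-\gamma|x-y|}\qquad\text{for all }z\in\D .
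\end{equation}

\textbf{Step 2: Averaging over the source.} Let $G(z)=(1-zU_\omega)^{-1}$.
From $(1-zU_\omega)\psi(z)=(1-z\zeta_xf(z))e_x$ we get
\begin{equation}\label{green}
G(z)e_x=\frac{\psi(z)}{1-z\zeta_xf(z)} .
\end{equation}
By (\ref{flux}) and $\|\psi\|=\|\tau\|$, we have
$1-|zf(z)|^2=(1-|z|^2)\|\psi(z)\|^2$. Hence
\begin{equation}\label{poisson}
(1-|z|^2)\,\|G(z)e_x\|^2=\frac{1-|zf(z)|^2}{|1-z\zeta_xf(z)|^2}.
\end{equation}
The integral of the right hand side over $\zeta_x\in\T$ equals one. The left
hand side is the Poisson integral, at $\bar z$, of the spectral measure
$\mu_x$ of $U_\omega$ and $e_x$. It follows that $\int_\T\mu_x\,d\zeta_x$ is
normalized Lebesgue measure. Writing $\E_x$ for the expectation over
$\zeta_x$, we conclude that
\begin{equation}\label{averaging}
\E_x\int g\,d\mu_x\le M\int_\T g(\lambda)\,d\lambda
\end{equation}
for all measurable $g\ge0$ which do not depend on $\zeta_x$. Also, by
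(\ref{green}) and (\ref{poisson}),
\begin{equation}\label{secondmoment}
(1-|z|^2)\,\E_x|G(z)(y,x)|^2\le M\,\frac{|\psi_y(z)|^2}{\|\psi(z)\|^2}
\le M|\psi_y(z)|^s .
\end{equation}
Here we used $\|\psi(z)\|\ge1$, which bounds the quotient by
$\min(1,|\psi_y(z)|^2)$.

\textbf{Step 3: Pure point spectrum.} For $0<r<1$ let
\[ p_r(y)=(1-r^2)\sum_{t\ge0}r^{2t}|U_\omega^t(y,x)|^2
=(1-r^2)\int_\T|G(r\lambda)(y,x)|^2\,d\lambda . \]
Then $\sum_yp_r(y)=1$, and $\E\,p_r(y)\le MAe^{-\gamma|x-y|}$ by
(\ref{infinite}) and (\ref{secondmoment}). Let $P_\lambda$ be the orthogonal
projection onto $\ker(U_\omega-\lambda)$. By Wiener's theorem on the Fourier
coefficients of a measure, $p_r(y)\to\sum_\lambda|P_\lambda(y,x)|^2$ as
$r\to1$. Dominated convergence gives $\E\sum_\lambda\|P_\lambda e_x\|^2=1$.
Thus $\mu_x$ is almost surely pure point. As $x$ is arbitrary, so is the
spectrum of $U_\omega$, and $Q(x,y)=\sum_\lambda|P_\lambda(x,y)|$.

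\textbf{Step 4: The bound on $Q$.} As $r\to1$, the operator
$(1-r)G(r\bar\lambda)$ converges strongly to $P_\lambda$. At every atom
$\lambda$ of $\mu_x$, (\ref{green}) therefore gives
\[ \psi_y(r\bar\lambda)=\frac{G(r\bar\lambda)(y,x)}{G(r\bar\lambda)(x,x)}
\longrightarrow\frac{P_\lambda(y,x)}{P_\lambda(x,x)} . \]
By Fatou's lemma, along any fixed sequence $r\to1$,
\[ Q_s(x,y):=\sum_\lambda|P_\lambda(y,x)|^s\,P_\lambda(x,x)^{1-s}
\le\liminf\int|\psi_y(r\bar\lambda)|^s\,d\mu_x(\lambda). \]
Another application of Fatou's lemma, with (\ref{averaging}) and
(\ref{infinite}), shows that $\E\,Q_s(x,y)\le MAe^{-\gamma|x-y|}$. Since
$|P_\lambda(x,y)|^2\le P_\lambda(x,x)P_\lambda(y,y)$, the Cauchy--Schwarz
inequality gives
\[ \E\,Q(x,y)\le\big(\E\,Q_s(x,y)\big)^{1/2}\big(\E\,Q_s(y,x)\big)^{1/2}
\le MAe^{-\gamma|x-y|}. \]
In particular, almost surely $\sum_ye^{\gamma'|y|}Q(x,y)<\infty$ for all $x$
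and all $\gamma'<\gamma$. Thus all vectors $P_\lambda e_x$ have the asserted
decay. Applying the Gram--Schmidt procedure to them in each eigenspace
produces the required basis.
\end{proof}

\begin{proof}[\textbf{Proof of Theorems~\ref{uniform} and~\ref{density}}]
Recall that our hypotheses are preserved under translations and under
$\zeta_n\mapsto\lambda\zeta_n$. For $M=1$, Proposition~\ref{fmuniform} gives
(\ref{hyp}) with $s=1/2$, $A=3$ and $\gamma=1/(16W^2)$. For general $M$,
Proposition~\ref{fmdensity} gives (\ref{hyp}) with $s=1/4$, because
$\psi_x=1$ and $|\psi_y|\le|R_\Lambda(y,x)|$ for $y\ne x$. Both theorems now
follow from Proposition~\ref{dynamics}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{rotor}}]
By (\ref{Wrotor}) we have $W\le4.2\max(K,5)$, so that $16W^2\le\ell$. Hence
(i) follows from Theorem~\ref{uniform}, and (ii) from the last assertion of
Proposition~\ref{dynamics}. For (iii) let $N=\ell\ln\ell$. By unitarity, the
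terms with $|n|\le N$ contribute at most $N^2$ for every $t$. For the others
we use $|U_\omega^t(n,0)|^2\le Q(n,0)$ and (i). Their contribution to the
expectation is at most
\[ 3\sum_{|n|>N}n^2e^{-|n|/\ell}\le C\ell N^2e^{-N/\ell}=CN^2 , \]
with an absolute constant $C$.
\end{proof}

\end{document}
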